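\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ob}{\bar\Omega}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Global regularity for generated Jacobian equations]{Sharp global regularity in the second boundary value problem for generated Jacobian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the second boundary value problem for generated Jacobian equations is solvable in $C^{2,\alpha}$ up to the boundary when the domains are $C^{1,\alpha}$ and the densities are $C^\alpha$. The generating function is $C^4$ and satisfies the weak condition A3w. The domains are convex with respect to it, but need not be uniformly or strictly so. For continuous densities we obtain global $W^{2,p}$ regularity for all finite $p$, with no smoothness of the boundaries. The results are new also for optimal transportation. The main tool is a Hessian comparison, under A3w, for a squared distance associated with the generating function.
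\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ and $\Omega^*$ be bounded Lipschitz domains in $\R^n$, $n\ge2$, carrying positive densities $f$ and $f^*$ with
\begin{equation}\label{mass}
\int_\Omega f=\int_{\Omega^*}f^*.
\end{equation}
We study the second boundary value problem
\begin{equation}\label{bvp}
|\det DTu|=\frac{f}{f^*\circ Tu}\quad\text{in }\Omega,\qquad Tu(\Omega)=\Omega^*,\qquad Tu:=Y(\cdot,u,Du).
\end{equation}
The mapping $Y$ comes from a generating function $g\in C^4(\Gamma)$ in the sense of Trudinger \cite{T14}. Here $\Gamma\subset\R^n\times\R^n\times\R$ is a domain whose fibres $I(x,y)=\{z\mid(x,y,z)\in\Gamma\}$ are intervals, and we make the standard assumptions:
\begin{itemize}
\item[{\bf A1}:] For each $x$, the mapping $(y,z)\mapsto(g,g_x)(x,y,z)$ is one-to-one.
\item[{\bf A2}:] $g_z<0$, and $E:=g_{xy}-g_z^{-1}g_{xz}\otimes g_y$ is invertible.
\item[{\bf A1*}:] For each $(y,z)$, the mapping $x\mapsto Q(x,y,z):=-g_y/g_z$ is one-to-one.
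\end{itemize}
The inverse of the mapping in A1 is written $(t,p)\mapsto(Y,Z)(x,t,p)$, and we put $A(x,t,p)=g_{xx}(x,Y,Z)$. Since $E\,DTu=D^2u-A(\cdot,u,Du)$, the equation in \eqref{bvp} is of Monge-Amp\`ere type. A solution is elliptic if this matrix is positive definite. The dual generating function $g^*$ is defined by $g(x,y,g^*(x,y,t))=t$, and we put $P(x,y,t)=g_x(x,y,g^*(x,y,t))$.

We need the weak Ma-Trudinger-Wang condition and the gradient control used in \cite{JT}.
\begin{itemize}
\item[{\bf A3w}:] $A_{pp}(\xi,\xi;\eta,\eta):=(D_{p_kp_l}A_{ij})\xi_i\xi_j\eta_k\eta_l\ge0$ whenever $\xi\cdot\eta=0$, $x\in\Ob$ and $Y(x,t,p)\in\Ob^*$.
\item[{\bf A5}:] There are an open interval $J_0$ and a constant $K_0$ such that, for $x\in\Ob$ and $y\in\Ob^*$, we have $J_0\subset g(x,y,I(x,y))$, and $|g_x(x,y,z)|<K_0$ if $g(x,y,z)\in J_0$.
\end{itemize}
The interval $J_0$ may be finite. Our convexity hypothesis on the domains is the following.
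\begin{itemize}
\item[{\bf C}:] The set $Q(\Omega,y,z)$ is convex whenever $y\in\Omega^*$ and $g(\cdot,y,z)$ is defined on $\Ob$ with values in $J_0$. The set $P(x,\Omega^*,t)$ is convex whenever $x\in\Omega$ and $t\in J_0$.
\end{itemize}
For $C^2$ domains, C follows from the non-uniform versions of the $Y$-convexity and $Y^*$-convexity assumed in \cite{JT}; see Section 2.1 there. Let $d$ denote the diameter of $\Ob$ in its path metric. Our main result is as follows.

\begin{theorem}\label{Th1}
Let $g\in C^4(\Gamma)$, $\Omega$ and $\Omega^*$ satisfy A1, A2, A1*, A3w, A5 and C. Let $0<\alpha<1$, let $\partial\Omega,\partial\Omega^*\in C^{1,\alpha}$, and let $f\in C^\alpha(\Ob)$, $f^*\in C^\alpha(\Ob^*)$ be positive and satisfy \eqref{mass}. Then for every $x_0\in\Ob$ and every $u_0$ with
\begin{equation}\label{u0}
[u_0-2K_0d,\,u_0+2K_0d]\subset J_0,
\end{equation}
problem \eqref{bvp} has an elliptic solution $u\in C^{2,\alpha}(\Ob)$ with $u(x_0)=u_0$ and range in $J_0$, for which $Tu:\Ob\to\Ob^*$ is a $C^{1,\alpha}$ diffeomorphism. If the boundaries are $C^{3,\alpha}$ and the densities are $C^{1,\alpha}$, then $u\in C^{3,\alpha}(\Ob)$.
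\end{theorem}

The regularity is in fact shared by all weak solutions. For $u\in C^0(\Ob)$ satisfying
\begin{equation}\label{range}
[\inf u-K_0d,\,\sup u+K_0d]\subset J_0,
\end{equation}
define $v(y)=\max_{x\in\Ob}g^*(x,y,u(x))$ on $\Ob^*$. We call $u$ a \emph{generalized solution} of \eqref{bvp} if the set $\{(x,y)\in\Ob\times\Ob^*\mid u(x)=g(x,y,v(y))\}$ carries a measure with marginals $f\,dx$ and $f^*dy$.

\begin{theorem}\label{Th2}
Let $g\in C^4(\Gamma)$, $\Omega$ and $\Omega^*$ satisfy A1, A2, A1*, A3w, A5 and C. Let $f,f^*$ lie between positive constants and satisfy \eqref{mass}. Then for $x_0\in\Ob$ and $u_0$ as in \eqref{u0} there is a generalized solution with $u(x_0)=u_0$. Every generalized solution $u$ has the following properties.
\begin{itemize}
\item[(i)] $u\in C^{1,\delta}(\Ob)$ for some $\delta>0$, and $Tu:\Ob\to\Ob^*$ is a bi-H\"older homeomorphism.
\item[(ii)] If $f\in C^0(\Ob)$ and $f^*\in C^0(\Ob^*)$, then $u\in W^{2,p}(\Omega)$ for all $p<\infty$.
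\item[(iii)] If $\partial\Omega,\partial\Omega^*\in C^{1,\alpha}$, $f\in C^\alpha(\Ob)$ and $f^*\in C^\alpha(\Ob^*)$, with $0<\alpha<1$, then $u\in C^{2,\alpha}(\Ob)$.
\end{itemize}
\end{theorem}

Jiang and Trudinger \cite{JT}, extending the optimal transportation theorem of Trudinger and Wang \cite{TW}, found solutions in $C^3(\Ob)$ for smooth densities and $C^4$ domains which are uniformly $Y$-convex and $Y^*$-convex. They also assumed either monotonicity of $A$ in $u$ or the strict form A3 of A3w. Trudinger \cite{T22} removed this last assumption, and Rankin \cite{R} proved global regularity of weak solutions in the monotone case. Both keep the smoothness and the uniform convexity. Theorem \ref{Th1} removes the uniform convexity and lowers the smoothness to the optimal level; see Remark \ref{sharp}.

More is known in optimal transportation, where $g=c(x,y)-z$ and $J_0=\R$. For $c=x\cdot y$, part (i) of Theorem \ref{Th2} is due to Caffarelli \cite{C92}, part (iii) to Collins and Tong \cite{CT}, following \cite{C96,CLW}, and part (ii) to Chen, Li and Wang \cite{CLiW}. Hong and Wang \cite{HW} recently proved (iii) for smooth costs satisfying the strict condition A3. Under A3w, Li, Wang and Wang \cite{LWW} have obtained global Sobolev and H\"older estimates on uniformly $c$-convex domains; we rely on the account of their preprint in \cite{JLLS}. Theorem \ref{Th2} requires strictness neither in A3w nor in the convexity of the domains, and it applies to all generating functions.

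The paper is arranged as follows. In Section \ref{S2} we prove an engulfing inequality up to the boundary, which gives Theorem \ref{Th2}(i). Our route to higher regularity is the monotonicity method of Collins and Tong \cite{CT} (see also Yuan \cite{Y}), which is based on the function $x\cdot Du$. Under A3w alone, sections might a priori be so eccentric that the nonlinear part of $g$ survives rescaling. In Section \ref{S3} we therefore construct a replacement for $x\cdot y$ for which the nonlinear terms have a favourable sign. This is the main step. Section \ref{S4} contains the monotonicity argument, Section \ref{S5} completes the proofs, and Section \ref{S6} treats reflectors and refractors.

\section{Geometry of sections}\label{S2}

\subsection{Notation and duality}
Until Section \ref{S54}, $u$ is a fixed generalized solution under the hypotheses of Theorem \ref{Th2}. Positive constants $C,c$ may depend on the data and on the range of $u$, but not on base points or heights of sections. We write $a\approx b$ for $ca\le b\le Ca$, and $\lambda=-g_z$.

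Fix a compact interval $J\subset J_0$ whose interior contains the interval in \eqref{range}. The set $\Sigma$ of $(x,y,z)\in\Gamma$ with $x\in\Ob$, $y\in\Ob^*$, $g(x,y,z)\in J$ is compact. Call $(y,z)$ \emph{admissible} if $(x,y,z)\in\Sigma$ for all $x\in\Ob$. By A5 this holds if $y\in\Ob^*$ and $g(\cdot,y,z)$ is close enough to $u$ at one point. For admissible $(y,z)$, the mapping $Q(\cdot,y,z)$ is a $C^3$ diffeomorphism of $\Ob$ onto a convex body, with uniform bounds. We call it the \emph{$(y,z)$-chart}. A \emph{$(y,z)$-segment} is a curve which is affine in this chart. Define $\Theta=\Theta(x,y,z)$ by $Q_{xx}(\xi,\xi)=Q_x\Theta(\xi,\xi)$, so that the Hessian in the chart is $\nabla^2w=D^2w-Dw\cdot\Theta$.

We have $\xi\cdot E\eta=\lambda(Q_x\xi)\cdot\eta=\xi\cdot P_y\eta$. Applying $\partial_y+Q\partial_z$ to $g_{xx}=A(x,g,g_x)$ and using $g_y=\lambda Q$, we get
\begin{equation}\label{Ap}
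A_p(\xi,\xi)=\Theta(\xi,\xi)+2\lambda^{-1}(\lambda_x\cdot\xi)\xi .
\end{equation}
Put
$$\ell_y=g(\cdot,y,v(y)),\qquad G(x,y)=u(x)-\ell_y(x),\qquad G^*(x,y)=v(y)-g^*(x,y,u(x)).$$
Then $G\approx G^*\ge0$, and the compact set $\{G=0\}$ projects onto both $\Ob$ and $\Ob^*$. In particular $u=\max_y\ell_y$, and $u,v$ are Lipschitz and semiconvex.

Interchanging $(x,t,g,P,u,\Omega)$ with $(y,z,g^*,Q,v,\Omega^*)$ preserves the conditions A1, A2, A1* taken together. Also, the inequality in A3w holds for $g$ at $(x,y,z)$ if and only if it holds for $g^*$ at the corresponding point \cite[Section 3]{T14}. Conditions A5 and C enter the regularity proof only through $\Sigma$ and the convex charts. The dual charts $P(x,\cdot,t)$ that we use have $t$ close to $u(x)$ or equal to some $\ell_y(x)$, so that $t\in J$. Moreover the pairs $(y,g^*(x,y,u(x)))$ are admissible. Hence each statement in Sections \ref{S2}--\ref{S4} has a dual, and dual objects are marked by a star.

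\subsection{Differential inequalities}
The first lemma is a form of the basic inequality of the convexity theory in \cite{T14,T21}.

\begin{lemma}\label{basic}
Let $(x,y_0,z_0)\in\Sigma$, $y\in\Ob^*$ and $w=\ell_y-g(\cdot,y_0,z_0)$. Then at $x$, with $\nabla^2$ formed from $\Theta(x,y_0,z_0)$,
$$\nabla^2w(\xi,\xi)\ge-C|\xi|\,|Dw\cdot\xi|-C|w|\,|\xi|^2 .$$
In particular, if $(y_0,z_0)$ is admissible, then along a $(y_0,z_0)$-segment $x_t$, $0\le t\le1$, in $\Ob$,
\begin{equation}\label{seg}
w''\ge-C|x_1-x_0|\,(|w'|+|w|).
\end{equation}
\end{lemma}

\begin{proof}
Let $t=\ell_y(x)$, $p_0=P(x,y_0,t)$ and $p_1=P(x,y,t)$, so that $p_1-p_0=Dw+O(|w|)$. By \eqref{Ap}, up to errors of the permitted size, $\nabla^2w(\xi,\xi)$ equals
$$\big[A(x,t,p_1)-A(x,t,p_0)-A_p(x,t,p_0)\cdot(p_1-p_0)\big](\xi,\xi).$$
The segment $[p_0,p_1]$ lies in $P(x,\Ob^*,t)$. There A3w gives $A_{pp}(\xi,\xi;\eta,\eta)\ge-C|\xi||\eta||\xi\cdot\eta|$ for all $\xi,\eta$. Now use Taylor's formula.
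\end{proof}

\begin{lemma}\label{ode}
{\rm(i)} If $k\ge0$ and $k''\le C_0(|k'|+k)$ on $[0,1]$, then $k(t)\ge c(1-t)k(0)$ and $k'(0)\ge-Ck(0)$, where $c,C$ depend only on $C_0$.

{\rm(ii)} If $|w_1'-w_2|\le\rho|w_1|$ and $w_2'\le e+\rho(|w_1|+|w_2|)$ on $[0,1]$, with $\rho$ small, then
$$w_1(1)\le a_1w_1(0)+a_2w_2(0)+\int_0^1a(t)(1-t)e(t)\,dt,$$
where $a_1$, $a_2$ and $a(t)$ are $1+O(\rho)$.
\end{lemma}

\begin{proof}
In (i), the maximum principle gives $k(t)\ge k(0)(e^{N(1-t)}-1)/(e^N-1)$ for large $N$. In (ii), write $w_1'=w_2+\beta_1w_1$ and $w_2'=\beta_2w_1+\beta_3w_2+\tilde e$, with $|\beta_i|\le\rho$ and $\tilde e\le e$. The propagator of this linear system from $t$ to $1$ has first row $\big(1+O(\rho),(1+O(\rho))(1-t)\big)$.
\end{proof}

\subsection{Engulfing}
For small $h>0$ define the sections
$$S_h(y)=\{x\in\Ob\mid G^*(x,y)\le h\},\qquad S_h^*(x)=\{y\in\Ob^*\mid G(x,y)\le h\}.$$
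Thus $S_h(y)=\{u\le g(\cdot,y,v(y)-h)\}$.

\begin{lemma}\label{sec}
Let $G(x_0,y_0)=0$, $z_0=v(y_0)$ and $S=S_h(y_0)$.
\begin{itemize}
\item[(i)] $S$ is convex in the $(y_0,z_0-h)$-chart. We call its dilation by $\frac12$ about its centroid, in this chart, the \emph{core} of $S$.
\item[(ii)] On the $(y_0,z_0)$-segment $x_t$ from $x_0$ to $x_1\in S$ we have $G(x_t,y_0)\le Cth$. Consequently $|S_h(y_0)|\le C|S_{h/2}(y_0)|$.
\item[(iii)] Let $F$ be one point of the core, or a subset of $S$ with $|F|\ge\theta|S|$. Then for all $y\in\Ob^*$,
$$\sup_SG(\cdot,y)\le C\big(h+\sup_FG(\cdot,y)\big),$$
where in the second case $C$ depends also on $\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We slide the level, as in \cite{T21}. Fix two points of $S$. For $h'\ge h$, let $N(h')$ be the maximum of $u-g(\cdot,y_0,z_0-h')$ on the $(y_0,z_0-h')$-segment joining them. Suppose $N(h)>0$. Since $N\le0$ at $h'=\max G^*(\cdot,y_0)$, and all intermediate pairs are admissible, $N(h')=0$ for some $h'>h$. This maximum is attained at an interior point $x$ of the segment. If $G(x,y)=0$, then $k=g(\cdot,y_0,z_0-h')-\ell_y$ is nonnegative on the segment, positive at its ends and zero at $x$. This contradicts \eqref{seg} and Lemma \ref{ode}(i).

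(ii) The segment lies within $Ch$ of the $(y_0,z_0-h)$-segment with the same ends, so $G(x_t,y_0)\le Ch$. Let $\beta(t)=C_1h(1-e^{-Nt})$. Suppose that $G(x_t,y_0)-\beta(t)$ has a positive maximum, which is interior if $C_1$ is large. At that point choose $y$ with $G(x_t,y)=0$. Then $w=\ell_y-\ell_{y_0}$ satisfies $|w|\le Ch$, $w'=\beta'$ and $w''\le-N\beta'$ there. This contradicts \eqref{seg} if first $N$ and then $C_1$ are large. The volume bound follows by dilating about $x_0$.

(iii) On $S$, the function
\begin{equation}\label{k}
k=g(\cdot,y_0,z_0-h)-\ell_y\quad\text{satisfies}\quad G(\cdot,y)\le k\le G(\cdot,y)+Ch .
\end{equation}
In either case there is $\tau<1$, depending only on the data and $\theta$, such that the dilation of $S$ by $\tau$ about any $x\in S$ meets $F$. Apply Lemma \ref{ode}(i) to $k$ on segments starting at $x$.
\end{proof}

Interior engulfing properties under A3w were proved in \cite{FKM,GK}. The next inequality holds up to the boundary.

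\begin{lemma}\label{engulf}
For all $x,x_1\in\Ob$ and $y,y_0\in\Ob^*$,
$$G(x,y)\le C\{G(x,y_0)+G(x_1,y_0)+G(x_1,y)\}.$$
\end{lemma}

\begin{proof}
Since $G$ is bounded, it suffices to show that $G(x,y)\le Ch$ when $h$ is small, $x,x_1\in S:=S_h(y_0)$ and $y,y_0\in S_h^*(x_1)$. Let $F$ be the set of $y'$ such that $G(x',y')=0$ for some $x'$ in the core of $S$. The definition of generalized solution gives $|F|\ge c|S|$. By Lemma \ref{sec}(iii),
\begin{equation}\label{SF}
G\le C_1h\quad\text{on }S\times F,
\end{equation}
with $C_1\ge1$. In particular $F\subset S^*:=S^*_{C_1h}(x_1)$, so $|S|\le C|S_h^*(x_1)|$ by doubling. The dual argument gives $|S^*_h(x_1)|\le C|S|$, and hence $|F|\ge c|S^*|$. Now \eqref{SF} and the dual of Lemma \ref{sec}(iii) show that $G(x,\cdot)\le Ch$ on $S^*$, which contains $y$.
\end{proof}

In particular,
\begin{equation}\label{sym}
G(x,y_0)\approx G(x_0,y)\qquad\text{if }G(x_0,y_0)=G(x,y)=0.
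\end{equation}

\begin{lemma}\label{size}
There is $\delta>0$ such that $S_h(y_0)$ contains a ball of radius $ch^{1-\delta}$, has diameter at most $Ch^\delta$, and has measure at most $Ch^{n/2}$.
\end{lemma}

\begin{proof}
Let $G(x_0,y_0)=0$, let $x_t$ be a $(y_0,v(y_0))$-segment from $x_0$ of length at most $\rho$, and put $U(t)=G(x_t,y_0)$. Suppose $U$ is differentiable at $t\in(0,1)$, and choose $y$ with $G(x_t,y)=0$. The function $w(\tau)=(\ell_y-\ell_{y_0})(x_{\tau t})$ has $w(1)=U(t)$, $w'(1)=tU'(t)$ and, by \eqref{sym}, $w(0)\le-cU(t)$. Lemma \ref{ode}(ii), applied to $-w(1-\tau)$, gives $tU'\ge(1-C\rho)(1+c)U$. For a small fixed $\rho$ it follows that $U(t)\le Ct^{1/(1-\delta)}$ for some $\delta>0$. Since $\Omega\cap B_{c\rho}(x_0)$ contains a ball of fixed radius, the first assertion follows.

Next let $S=S_h(y_0)$, and work in its chart with the centroid $x_c$ as origin. For $y\in S^*_h(x_0)$, Lemma \ref{engulf} shows that the function $k$ in \eqref{k} satisfies $0\le k\le Ch$ on $S$. By Lemma \ref{ode}(i) and the inclusion $-S\subset nS$, we have $|Dk(x_c)\cdot\xi|\le Ch$ for $\xi\in S$. Also $P(x_c,y,u(x_c))=p_c-Dk(x_c)+O(h)$, where $p_c$ does not depend on $y$. So in the chart $P(x_c,\cdot,u(x_c))$, the set $S_h^*(x_0)$ lies in a translate of $Ch$ times the polar body of $S-S$. Therefore
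$$\diam S^*_h(x_0)\le Ch^\delta,\qquad |S^*_h(x_0)|\,|S|\le Ch^n .$$
We saw in the proof of Lemma \ref{engulf} that $|S_h^*(x_0)|\approx|S|$. Duality completes the proof.
\end{proof}

By Lemma \ref{size} and its dual, $\{G=0\}$ is the graph of a bijection $T:\Ob\to\Ob^*$, which pushes $f\,dx$ forward to $f^*dy$. Since $G(x_0,Tx)\le CG(x,Tx_0)\le C|x-x_0|$, we have $T\in C^\delta$, and dually $T^{-1}\in C^\delta$. By invariance of domain, $T(\partial\Omega)=\partial\Omega^*$. Finally $Du=P(\cdot,T,u)$, so $T=Tu$. This proves Theorem \ref{Th2}(i).

By semiconvexity, $T$ is a continuous $BV$ mapping, and $E\,DT=D^2u-A\,dx$ is a nonnegative symmetric matrix measure. We use the chain rule and the divergence theorem for continuous $BV$ functions without comment. By Aleksandrov's theorem, $T$ and $T^{-1}$ are differentiable almost everywhere. They preserve null sets, so their pointwise derivatives are inverse to each other, and $|\det DT|=f/f^*\circ T$, almost everywhere.

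\section{Construction of a squared distance}\label{S3}

\subsection{Geodesics}
Let $m=\lambda^{1/2}$ and $H=E/m$, and write $H(\xi,\eta)=\xi\cdot H\eta$. This normalization is self-dual: $m^*=1/m$ and $H^*=H^t$. In optimal transportation, $H$ is the pseudo-Riemannian metric of Kim and McCann \cite{KM}, which is also used in \cite{HW}, and the curves below are its geodesics.

Fix $x_0\in\Ob$, $y_0=Tx_0$ and $z_0=v(y_0)$. After affine changes of coordinates, $x_0=y_0=0$ and $H(0,0,z_0)=I$. Consider curves $\gamma=(x(t),y(t))$, $0\le t\le1$, which are small in $C^1$ and have $y(0)=0$. We lift $\gamma$ by solving $\dot z=Q\cdot\dot y$, $z(0)=z_0$, and set
$$e(t)=H(x,y,z)(\dot x,\dot y),\qquad \cA(\gamma)=\int_0^1e\,dt .$$
The functional $\cA$ is $C^2$ on $C^1$ curves. The lift is equivalently given by $\frac d{dt}g=g_x\cdot\dot x$, so $e$ and $\cA$ are self-dual.

For $\gamma\in C^2$ put $k(x,t)=Q(x,y(t),z(t))\cdot\dot y(t)$. Its partial derivatives will be evaluated at $x=x(t)$. Put
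$$b(t)=H\dot y=mk_x,\qquad b^*(t)=H^t\dot x,\qquad a=m_x/m .$$
Since $e=mk_x\cdot\dot x$, a variation $(\xi,0)$ of $\gamma$ produces
\begin{equation}\label{de}
\begin{gathered}
\delta e[\xi,0]=e\,a\cdot\xi+m\Big\{\frac d{dt}(k_x\cdot\xi)-k_{xt}\cdot\xi\Big\}+H_z(\dot x,\dot y)\,\delta z,\\
\delta\dot z=k_x\cdot\xi+(Q_z\cdot\dot y)\,\delta z,\qquad\delta z(0)=0 .
\end{gathered}
\end{equation}
Let $\omega$ solve $\dot\omega+(Q_z\cdot\dot y)\omega=H_z(\dot x,\dot y)$ with $\omega(1)=0$, and let $\beta=(\dot m+\omega)/m$. Then $\int H_z(\dot x,\dot y)\delta z=-\int\omega\,k_x\cdot\xi$, and so
$$\cA'[\xi,0]=[b\cdot\xi]_0^1+\int_0^1\{e\,a-m(k_{xt}+\beta k_x)\}\cdot\xi\,dt .$$
We call $\gamma$ a \emph{geodesic} if it satisfies
\begin{equation}\label{geo}
k_{xt}+\beta k_x=0
\end{equation}
and the dual equation. The term $e\,a$ is left out so that geodesics will stay in the domains. Along a geodesic, for variations with $\eta(0)=0$,
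\begin{equation}\label{first}
\cA'[\xi,\eta]=[b\cdot\xi+b^*\cdot\eta]_0^1+\int_0^1e\,(a\cdot\xi+a^*\cdot\eta)\,dt .
\end{equation}

We have $\lambda k_x=P_y\dot y$, and $\partial_tg(x,y(t),z(t))=0$ at $x=x(t)$. Hence the geodesic equations take the form
\begin{equation}\label{geo2}
\ddot y+\Theta^*(\dot y,\dot y)=\mu^*\dot y,\qquad \ddot x+\Theta(\dot x,\dot x)=\mu\dot x,
\end{equation}
where $\mu^*=\lambda^{-1}(\lambda_y+\lambda_zQ)\cdot\dot y-\beta$ and $\mu$ is its dual. Both $\mu$ and $\mu^*$ are $C^1$ mappings from $C^1$ curves to $C^0[0,1]$, of size $O(\sup|\dot\gamma|)$. By the contraction principle, if $\rho=|x^0|+|x^1|+|y^1|$ is small, there is a unique small geodesic from $(x^0,0)$ to $(x^1,y^1)$. As an element of $C^2$, it is a $C^1$ function of the end points.

By \eqref{geo2}, $|\ddot x|\le C\rho|\dot x|$ and $|\ddot y|\le C\rho|\dot y|$, so
$$\dot x=x^1-x^0+O(\rho|x^1-x^0|),\qquad \dot y=y^1+O(\rho|y^1|).$$
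Linearizing \eqref{geo2}, we see that the derivative $(\xi,\eta)$ of $\gamma$ under a unit displacement of an end point is within $C\rho$ of an affine function of $t$ in $C^1$. If $y^1$ is kept fixed, then $|\eta|_{C^1}\le C|y^1|$.

Define $\sigma(x^0,x^1,y^1)=\cA(\gamma)$. From \eqref{geo} and \eqref{geo2}, $\dot e=(\dot m/m+\mu-\beta)e$. Thus
\begin{equation}\label{echi}
e(t)=\sigma\chi(t),\qquad\chi=1+O(\rho),
\end{equation}
where $\chi$ is $C^1$ in $t$ and the end points. By \eqref{first},
\begin{equation}\label{dsigma}
\sigma_{x^0}=-b(0)+O(|\sigma|),\qquad\sigma_{x^1}=b(1)+O(|\sigma|),\qquad\sigma_{y^1}=b^*(1)+O(|\sigma|).
\end{equation}
From now on $\rho$ is smaller than a suitable constant independent of $x_0$.

\begin{lemma}\label{inside}
A geodesic with end points in $\Ob\times\Ob^*$ lies in $\Ob\times\Ob^*$.
\end{lemma}

\begin{proof}
Let $N$ be the larger of $\max_t\dist(x(t),\Omega)$ and $\max_t\dist(y(t),\Omega^*)$, and suppose $N>0$. By duality we may assume that it is the first. Then $\dist(x(t),\Omega)-Nt(1-t)$ has a positive interior maximum at some $t_1$. Let $\bar x\in\Ob$ and $\bar y\in\Ob^*$ be nearest to $x(t_1)$ and $y(t_1)$, and let $\nu$ be the unit vector from $\bar x$ towards $x(t_1)$.

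In the $(\bar y,z(t_1))$-chart, $\Omega$ has a supporting hyperplane at $\bar x$ whose preimage is a $C^3$ hypersurface with normal $\nu$ at $\bar x$. Let $w$ be the signed distance to this hypersurface. Near $x(t_1)$ we have $w\le\dist(\cdot,\Omega)$, with equality and $Dw=\nu$ at $x(t_1)$. Hence at $t_1$,
$$|\nu\cdot\dot x|\le N,\qquad \frac{d^2}{dt^2}w(x(t))\le-2N.$$
On the other hand, at $(\bar x,\bar y,z(t_1))$ the form $\nabla^2w$ vanishes on $\nu^\perp$. Since $D^2w$ and $\Theta$ are Lipschitz, \eqref{geo2} gives $\frac{d^2}{dt^2}w(x(t))\ge-C\rho|\nu\cdot\dot x|-C\rho^2N$ at $t_1$. This is a contradiction for small $\rho$.
\end{proof}

\subsection{Hessian comparison}

\begin{lemma}\label{hess}
Let $x^0,x^1\in\Ob$, $y^1\in\Ob^*$ and $i\in\{0,1\}$. Then for all $\zeta\in\R^n$,
$$(-1)^{i+1}\big\{\zeta\cdot D_{x^i}b(i)\zeta-b(i)\cdot\Theta(\zeta,\zeta)\big\}\le C|\zeta|\,|b(i)\cdot\zeta|+C|\sigma|\,|\zeta|^2,$$
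where $\Theta$ is evaluated at $(x(i),y(i),z(i))$.
\end{lemma}

\begin{proof}
Let $r=|y^1|$. We may assume $r>0$, since otherwise $b\equiv0$. As $|b|\approx r$ and $|D_{x^i}b(i)|\le Cr$, it suffices to bound the left side by $C|\sigma|$ for unit vectors $\zeta\perp b(i)$.

\emph{Step 1: the second variation.} Let $\cI=\cA''(\gamma)$, and let $\|\cdot\|$ be the norm of $H^1(0,1)$. We consider $C^1$ variations $K=(\xi,\eta)$, $K'=(\xi',\eta')$ with $\eta(0)=\eta'(0)=0$. The first and second variations of $z$ are uniformly bounded by $C\|K\|$ and $C\|K\|\|K'\|$. Hence
\begin{equation}\label{Ia}
\begin{gathered}
\Big|\cI(K,K')-\int_0^1(\dot\xi\cdot\dot\eta'+\dot\xi'\cdot\dot\eta)\Big|\le C\rho\|K\|\|K'\|,\\
|\cI((\xi,0),(\xi',0))|\le Cr\|\xi\|\|\xi'\| .
\end{gathered}
\end{equation}
The second bound holds because every term contains a factor $\dot y$.

Let $\kappa\in C^1$ vanish at $0$ and $1$, with $|\kappa|_{C^1}\le C$. For every $C^2$ curve, reparametrization gives $\delta e[\kappa\dot\gamma]=\kappa\dot e+2\dot\kappa e$, so that $\cA'[\kappa\dot\gamma]=\int\dot\kappa e$. Differentiate this identity in a direction $K\in C^2$, and estimate the term $\cA'[\kappa\dot K]$ by \eqref{first}. We get
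\begin{equation}\label{Ib}
\cI(\kappa\dot\gamma,K)=\int_0^1\dot\kappa\,\delta e[K]\,dt+O(|\sigma|\|K\|),
\end{equation}
and by density this holds for $K\in C^1$.

Call $\xi$ \emph{tangential} if $b\cdot\xi\equiv0$. For such $\xi$, \eqref{de} and \eqref{geo} give
\begin{equation}\label{tang}
\delta z=0,\qquad k_{xx}(\xi,\dot x)+k_x\cdot\dot\xi=0,\qquad\delta e[\xi,0]=e\,a\cdot\xi .
\end{equation}
The second variation of $z$ solves $\delta^2\dot z=k_{xx}(\xi,\xi)+(Q_z\cdot\dot y)\delta^2z$. Therefore
\begin{align*}
\cI((\xi,0),(\xi,0))&=\int_0^1\Big\{\frac emm_{xx}(\xi,\xi)+mk_{xxx}(\xi,\xi,\dot x)+2mk_{xx}(\xi,\dot\xi)-\omega k_{xx}(\xi,\xi)\Big\}\\
&=[mk_{xx}(\xi,\xi)]_0^1+\int_0^1\Big\{\frac emm_{xx}-m(k_{xxt}+\beta k_{xx})\Big\}(\xi,\xi).
\end{align*}
By \eqref{Ap}, for all $x$, $t$ and $\xi$,
$$k_{xx}(\xi,\xi)=k_x\cdot\Theta(\xi,\xi)=k_x\cdot A_p(\xi,\xi)-2\lambda^{-1}(\lambda_x\cdot\xi)(k_x\cdot\xi),$$
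with $A_p$ evaluated at $(x,g,g_x)$. Differentiate in $t$ with $x$ and $\xi$ fixed. At $x=x(t)$ we have $\partial_tg=0$, $\partial_tg_x=\lambda k_x$ and $k_{xt}=-\beta k_x$. So for $\xi\perp b$ we obtain $(k_{xxt}+\beta k_{xx})(\xi,\xi)=A_{pp}(\xi,\xi;b,b)$. By polarization, for tangential $\xi,\xi'$,
\begin{equation}\label{Ic}
\cI((\xi,0),(\xi',0))=[b\cdot\Theta(\xi,\xi')]_0^1-\mathcal M(\xi,\xi')+O(|\sigma|\|\xi\|\|\xi'\|),
\end{equation}
where $\mathcal M(\xi,\xi')=\int_0^1mA_{pp}(\xi,\xi';b,b)\,dt$. By A3w and Lemma \ref{inside},
\begin{equation}\label{Mpos}
0\le\mathcal M(\xi,\xi)\le Cr^2\|\xi\|^2\qquad\text{for tangential }\xi .
\end{equation}

\emph{Step 2: decomposition of the Jacobi field.} Let $V=(\xi,\eta)$ be the derivative of $\gamma$ when $x^i$ moves in the direction $\zeta$. Since $\zeta\perp b(i)$, \eqref{echi} and \eqref{dsigma} give $\delta e[V]=O(|\sigma|)$. Differentiating \eqref{first}, we find
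\begin{equation}\label{jac}
\begin{gathered}
\cI(V,V)=(-1)^{i+1}\zeta\cdot D_{x^i}b(i)\zeta+O(|\sigma|),\\
\cI(V,K)=O(|\sigma|\|K\|)\quad\text{if }K(0)=K(1)=0 .
\end{gathered}
\end{equation}
Let $\nu=b/|b|$. Since $|\dot b|\le C\rho r$ and $\dot y\cdot\nu\approx r$, the function $\kappa=(\eta\cdot\nu)/(\dot y\cdot\nu)$ is bounded in $C^1$. It vanishes at both ends. Write
$$V=V_1+V_2+V_3,\qquad V_1=\kappa\dot\gamma,\quad V_2=(\xi_0,0),\quad V_3=(\vartheta\nu,\eta_0),$$
where $\xi_0\perp\nu$ and $\vartheta$ is scalar. By the choice of $\kappa$, also $\eta_0\perp\nu$. All three fields are bounded in $C^1$, and $V_1,V_3$ vanish at both ends.

We know that $\delta e=O(|\sigma|)$ for $V$, $V_1$ and $V_2$. Hence the same is true for $V_3$. By \eqref{de} and \eqref{geo}, $\delta e[\vartheta\nu,0]=|b|\dot\vartheta+O(\rho r\|\vartheta\|+|\sigma|)$. Also $\delta e[0,\eta_0]$ has $L^2$ norm at most $C\rho\|\eta_0\|$, because each of its terms contains $\dot x$. It follows that
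\begin{equation}\label{theta}
r\|\vartheta\|\le C(\rho\|\eta_0\|+|\sigma|).
\end{equation}

\emph{Step 3: absorption.} Let $M=\mathcal M(\xi_0,\xi_0)$. We test \eqref{jac} with $K=(\eta_0,0)$, in which $\eta_0$ is used as a tangential variation of $x$. By \eqref{Ib} and \eqref{tang}, $\cI(V_1,K)=O(|\sigma|\|\eta_0\|)$. By \eqref{Ic}, \eqref{Mpos} and the Cauchy-Schwarz inequality for $\mathcal M$,
$$|\cI(V_2,K)|\le C(r\sqrt M+|\sigma|)\|\eta_0\|.$$
By \eqref{Ia} and \eqref{theta}, $\cI(V_3,K)\ge c\|\eta_0\|^2-C|\sigma|\|\eta_0\|$. Consequently
$$\|\eta_0\|\le C(r\sqrt M+|\sigma|),\qquad\|\vartheta\|\le C(\rho\sqrt M+|\sigma|/r).$$
Since $|\sigma|\le Cr$ and $M\le C$, \eqref{Ia} now gives
$$|\cI(V_3,V_3)|\le C\big(r\|\vartheta\|^2+\|\vartheta\|\|\eta_0\|+\rho\|\eta_0\|^2\big)\le C\rho M+C|\sigma| .$$
By \eqref{Ib}, $\cI(V_1,V_j)=O(|\sigma|)$ for $j=1,2,3$. By \eqref{jac}, $\cI(V,V_3)=O(|\sigma|)$. Using \eqref{Ic}, we conclude that
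\begin{align*}
\cI(V,V)&=\cI(V_2,V_2)-\cI(V_3,V_3)+O(|\sigma|)\\
&\le(-1)^{i+1}b(i)\cdot\Theta(\zeta,\zeta)-(1-C\rho)M+C|\sigma| .
\end{align*}
As $M\ge0$, the lemma follows from \eqref{jac}.
\end{proof}

\subsection{Comparison with sections}
For $x\in\Ob$ in a fixed small neighbourhood of $0$, put
$$\psi(x)=\sigma(0,x,Tx).$$
We abbreviate $S_h(y_0)$ to $S_h$, and $\ell_{y_0}$ to $\ell_0$.

\begin{lemma}\label{comp}
{\rm(i)} $G(x,0)\le C\psi(x)$, and the lift of the geodesic from $(0,0)$ to $(x,Tx)$ satisfies $|z(1)-v(Tx)|\le C\psi(x)$.

{\rm(ii)} $\psi\le Ch$ on the dilation of $S_h$ by $\frac12$ about $0$ in the $(0,z_0)$-chart.
\end{lemma}

\begin{proof}
(i) Let $y=Tx$ and $F(t)=g(x(t),y(t),z(t))-\ell_0(x(t))$. Then $F(0)=\dot F(0)=0$. With $w=\ell_0-g(\cdot,y(t),z(t))$, we have $F=-w$ and $\dot F=-Dw\cdot\dot x$. By \eqref{geo2} and Lemmas \ref{basic} and \ref{inside},
$$\ddot F=me-\nabla^2w(\dot x,\dot x)+\mu\dot F\le me+C\rho(|F|+|\dot F|).$$
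Lemma \ref{ode}(ii) and \eqref{echi} give $F(1)\le c_1\psi$ for some $c_1\approx1$. With $\tau=z(1)-v(y)$, this inequality and its dual read
$$G(x,0)-\bar\lambda\tau\le c_1\psi,\qquad G^*(0,y)+\tau\le c_2\psi,$$
where $\bar\lambda,c_2\approx1$. Since $G,G^*\ge0$, both assertions follow.

(ii) Let $x_\tau$, $0\le\tau\le2$, be the $(0,z_0)$-segment from $0$ to $x_2\in S_h$. Put $x=x_1$, $y=Tx$, and
$$w_1(\tau)=\sigma(x_{1-\tau},x,y),\qquad w_2(\tau)=b(0)\cdot x'_{1-\tau},$$
where $b$ belongs to the geodesic from $(x_{1-\tau},0)$ to $(x,y)$. By \eqref{dsigma} and Lemma \ref{hess} with $i=0$, Lemma \ref{ode}(ii) applies with $e=0$. For $\tau=0$ the geodesic has $x(t)\equiv x$, so $w_1(0)=0$. Hence $\psi(x)\le2\max\{w_2(0),0\}$.

Along this last geodesic $g\equiv\ell_0(x)$, and $p(t)=P(x,y(t),\ell_0(x))$ solves $\ddot p=\mu^*\dot p$ with $\dot p=mb$. Let $w=\ell_y-\ell_0$. Lemma \ref{sec}(ii) gives $0\le w(x)\le Ch$. Thus, for some $c_3\approx1$,
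$$b(0)=c_3(p(1)-p(0))=c_3Dw(x)+O(h).$$
Finally $w(x_2)\le G(x_2,0)\le Ch$. So \eqref{seg} and Lemma \ref{ode}(ii), applied to $-w(x_{1+\tau})$, give $Dw(x)\cdot x_1'\le Ch$. Therefore $w_2(0)\le Ch$.
\end{proof}

\section{Monotonicity}\label{S4}

We now run the argument of Collins and Tong \cite{CT} with $\psi$ in place of $x\cdot Du$. Chen, Li and Wang \cite{CLiW} observed that the errors due to the densities need only be small on average over the scales. We replace the blow-up analysis of those papers by an estimate for a second moment.

\begin{lemma}\label{mono}
If $f\in C^0(\Ob)$ and $f^*\in C^0(\Ob^*)$, then $\diam S_h(y_0)\le C_\ep h^{1/2-\ep}$ for every $\ep>0$, uniformly in $y_0$.
\end{lemma}

\begin{proof}
We keep the notation of Section \ref{S3}. Below, $o(1)$ tends to zero with $s$, uniformly in $x_0$. Let $\phi(t)=(1-t)_+^2$; the functions $\phi$ and $\phi'$ are always evaluated at $\psi/s$. Put
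$$M_0(s)=\int_\Omega\phi\,dx,\qquad M_2(s)=\int_\Omega|x|^2\phi\,dx,\qquad R=\sup_{\{\psi<s\}}|x| .$$
By Lemmas \ref{comp} and \ref{sec}(ii), the set $\{\psi\le s\}$ lies in the relative interior of $S:=S_{Cs}$ in $\Ob$, and $|\{\psi<s/2\}|\ge c|S|$. By convexity in the chart, $|S\cap B_{\tau R}|\le C\tau|S|$ for $\tau>0$. Hence
\begin{equation}\label{mom}
M_0\approx|S|,\qquad M_2\approx R^2M_0,\qquad\diam S_{cs}\le CR .
\end{equation}
Let $W=H\,DT$, with $H$ evaluated at $(x,Tx,v(Tx))$. This is a nonnegative symmetric matrix measure, and $\tr W\le C(\Delta u+C\,dx)$. The perimeter of a convex body is at most $n$ times its volume divided by its inradius. So Lemma \ref{size} gives
\begin{equation}\label{per}
\mathcal H^{n-1}(\partial S)+\int_{\operatorname{int}S}\tr W\le Cs^{\delta-1}M_0 .
\end{equation}

\emph{Step 1: a vector field.} Using the geodesic from $(0,0)$ to $(x,y)$, define $C^1$ fields $X(x,y)$ and $X^*(x,y)$ by
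$$H(x,y,g^*(x,y,u(x)))^tX=b^*(1),\qquad H(x,y,v(y))X^*=b(1).$$
Let $y=Tx$ and $\psi(x)\le s$. By Lemma \ref{comp}(i) and \eqref{echi},
\begin{equation}\label{X}
X=\dot x(1)+O(\psi|x|)=x+o(1)|x|,\qquad X_x=I+o(1),\qquad X\cdot b(1)=(1+o(1))\psi .
\end{equation}
Differentiate the identity $b^*(1)\cdot\eta=m^*X\cdot P_y(x,y,u(x))\eta$ in $y$. This gives
$$\eta\cdot D_yb^*(1)\eta=H(X_y\eta,\eta)+b^*(1)\cdot\Theta^*(\eta,\eta)+O(|\eta|\,|b^*(1)\cdot\eta|).$$
By Lemma \ref{comp}(i), $\Theta^*$ here differs by $O(\psi)$ from its value at the end of the lifted geodesic. So the dual of Lemma \ref{hess}, with $i=1$, yields
$$H(X_y\eta,\eta)\le C|\eta|\,|H(X,\eta)|+Cs|\eta|^2 .$$
Write $W$ pointwise as a sum of terms $\zeta\otimes\zeta$, and note that $\tr(X_yH^{-1}\zeta\otimes\zeta)=H(X_y\eta,\eta)$ for $\eta=H^{-1}\zeta$. Together with \eqref{dsigma}, this gives the following inequalities between measures, for the field $X(x,Tx)$:
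\begin{align*}
\dv X&\le(n+o(1))\,dx+C\mathcal R,\\
X\cdot D\psi&\ge(1-o(1))\psi\,dx+W(X,X)-Cs\mathcal R .
\end{align*}
Here $\mathcal R=s^{\delta/2-1}W(X,X)+s^{1-\delta/2}\tr W$, which dominates both $(W(X,X)\tr W)^{1/2}$ and $s\tr W$. By Lemma \ref{inside} and \eqref{X}, the outer normal component of $X$ on $\partial\Omega$ is at least $-Cs$.

Let $w\in C^1$ satisfy $0\le w\le1$ and $|x||Dw|\le2$ on $\{\psi<s\}$, and apply the divergence theorem to $w\phi X$. By \eqref{per}, the errors from the boundary and from $\tr W$ are $o(1)M_0$. Since $\phi\le|\phi'|$, the first term of $\mathcal R$ is absorbed by the term $w|\phi'|W(X,X)/s$. We then discard the singular part of $W$. Let $W_a$ be the density of its absolutely continuous part, and let $q=W_a(X,X)/\psi$. We obtain
\begin{equation}\label{main}
\int w|\phi'|\frac\psi s(1+q)\,dx\le\int(nw+X\cdot Dw)\phi\,dx+o(1)M_0 .
\end{equation}

\emph{Step 2: the volume.} The dual of \eqref{main} holds on $\Omega^*$, with the same function $\psi$ on the graph of $T$. Almost everywhere $W_a^*=H^tW_a^{-1}H$, so $q^*=W_a^{-1}(b(1),b(1))/\psi$. By the Cauchy-Schwarz inequality and \eqref{X}, $qq^*\ge1-o(1)$. By continuity of the densities, the Jacobian of $T$ on $S$ is a constant times $1+o(1)$. Take $w=1$ in \eqref{main} and in its dual, change variables in the latter, and add. With
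$$N=\frac{sM_0'}{M_0}=\frac1{M_0}\int|\phi'|\frac\psi s\,dx,\qquad \mathcal D=\frac1{M_0}\int|\phi'|\frac\psi s\,\frac{(q-1)^2}q\,dx,$$
the result is $4N+\mathcal D\le2n+o(1)$. Given $\ep\in(0,1)$, we thus have, for $s\le s_\ep$,
\begin{equation}\label{defect}
0\le\mathcal D\le2(n-2N+\ep^2).
\end{equation}
In particular $M_0(s)\ge c_\ep s^{n/2+\ep}$. Also, by \eqref{mom} and Lemma \ref{size},
\begin{equation}\label{total}
\int_s^{s_\ep}(n-2N)\frac{d\tau}\tau=2\log\frac{s^{-n/2}M_0(s)}{s_\ep^{-n/2}M_0(s_\ep)}\le C_\ep .
\end{equation}

\emph{Step 3: the second moment.} Take $w=1-|x|^2/R^2$ in \eqref{main}, and use the inequality $1+q\ge2-\ep-(q-1)^2/(\ep q)$. After decreasing $s_\ep$, we get
$$(n+2)M_2-2sM_2'\le R^2M_0\big\{n-2N+\ep^2+\ep N+\mathcal D/\ep\big\}.$$
By \eqref{mom} and \eqref{defect},
$$\frac{sM_2'}{M_2}\ge\frac n2+1-C\ep-\frac C\ep(n-2N+\ep^2).$$
Integrating and using \eqref{total}, we find $M_2(s)\le C_\ep s^{n/2+1-C\ep}$. Hence $R^2\le CM_2/M_0\le C_\ep s^{1-C\ep}$, and \eqref{mom} completes the proof.
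\end{proof}

\section{Proof of the main theorems}\label{S5}

\subsection{Blow-up}
Assume that the densities are continuous, and let
$$\cE(x,y)=D_yD_x\big[g(x,y,v(y))\big]=g_{xy}+g_{xz}\otimes Dv(y).$$
This matrix is bounded and equals $E$ on the graph of $T$. Integrating it, we get $G(x,Tx_0)+G(x_0,Tx)\le C|x-x_0||Tx-Tx_0|$. So Lemma \ref{mono} and its dual show that $T$ and $T^{-1}$, and hence $\cE$, are $C^\beta$ for all $\beta<1$. Moreover, for $h\le h_\ep$,
\begin{equation}\label{round}
\Ob\cap B_{h^{1/2+\ep}}(x_0)\subset S_h(Tx_0)\subset B_{h^{1/2-\ep}}(x_0).
\end{equation}

Given a base point $(x_0,y_0=Tx_0)$, we now use $Q(\cdot,y_0,v(y_0))$ and $P(x_0,\cdot,u(x_0))$ as coordinates, and absorb their Jacobians into the densities. Both domains become convex. After affine changes, the base point is the origin and $\cE(0,0)=I$. Writing $\bar\cE$ for various averages of $\cE$ over segments, we have
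\begin{gather}
G(x,y')+G(x',y)-G(x,y)-G(x',y')=(x-x')\cdot\bar\cE(y-y'),\label{cross}\\
G_x(x,y)=\bar\cE(Tx-y),\qquad G_y(x,y)=\bar\cE^t(T^{-1}y-x),\label{grad}
\end{gather}
and $\cE(x,Tx)DT$ is symmetric and nonnegative. These properties persist under affine changes of $x$ and of $y$, and under multiplication of $G$ and $\cE$ by a positive constant. In what follows, $\Pi$ is either $\R^n$ or $\{x_n>0\}$.

\begin{lemma}\label{unif}
Consider a sequence of such rescaled problems in which, on $B_R$, both domains converge to $\Pi$ and $\cE\to I$ uniformly. Suppose that $r<R$, $T(\Omega\cap B_r)\subset B_R$ and $\int_{\Omega\cap B_r}|Tx-x|\to0$. Then $Tx-x\to0$ uniformly on $\Ob\cap B_{r'}$ for each $r'<r$.
\end{lemma}

\begin{proof}
Let $(x,y)\in\bar\Pi\times\bar\Pi$, with $|x|\le r'$, be a limit of points of the graphs. By \eqref{cross}, $(x-x')\cdot(y-x')\ge0$ for all $x'\in\bar\Pi\cap B_r$. Taking $x'=x+t(y-x)$ with small $t>0$ gives $y=x$.
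\end{proof}

\begin{lemma}\label{blow}
Let $h_j\to0$, and take base points $x_j$ such that either
\begin{itemize}
\item[(a)] $\dist(x_j,\partial\Omega)\ge h_j^{1/3}$, in which case $\Pi=\R^n$; or
\item[(b)] $x_j\in\partial\Omega$ and $\partial\Omega,\partial\Omega^*\in C^{1,\alpha}$, in which case $\Pi=\{x_n>0\}$.
\end{itemize}
Along a subsequence there are matrices $L_j$, with $|L_j|\le h_j^{1/2-o(1)}$ and $|L_j^{-1}|\le h_j^{-1/2-o(1)}$, such that the following holds in the variables $L_j^{-1}x$, $h_j^{-1}L_j^ty$, with $G$ replaced by $G/h_j$. Both domains converge to $\Pi$, locally in $C^{1,\alpha}$ in case {\rm(b)}. Locally uniformly, $Tx-x\to0$, $\cE\to I$ and, after multiplication by a common constant, $f,f^*\to1$. The last three limits hold in $C^\alpha$ if the densities are $C^\alpha$. The sections of height $h_j$ become uniformly bounded sets with measure bounded below.
\end{lemma}

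\begin{proof}
We drop the index $j$. The section $S=S_h$ contains $0$. It lies within $Ch$ of a convex set of comparable measure whose inradius is at least $ch^{1-\delta}$. So the convex hull $K$ of $S\cup(-S)$ has $|K|\approx|S|$. By John's lemma choose $L$ with $LB_1\subset K\subset\sqrt n\,L\bar B_1$. The bounds on $L$ follow from \eqref{round}.

Rescaling multiplies $\cE-I$ by at most $|L||L^{-1}|=h^{-o(1)}$. Thus $\cE\to I$ uniformly on the whole region corresponding to $|x|,|y|\le h^{1/4}$, which contains all points used below. The $C^\alpha$ seminorms of $\cE$, of the normalized densities and of the boundary normals are multiplied by at most $h^{\alpha/2-o(1)}$. In case (a) both domains converge to $\R^n$, since $T^{-1}\in C^\beta$ for all $\beta<1$. In case (b) they converge to half-spaces $\{x\cdot\nu>0\}$ and $\{y\cdot\nu^*>0\}$.

We now work in the new variables, with $U=G(\cdot,0)$. By \eqref{cross} and Lemma \ref{engulf},
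\begin{equation}\label{pair}
|x\cdot\bar\cE y|\le C\{G(x,0)+G(0,y)\}.
\end{equation}
Letting $x$ range over $S$ and using \eqref{sym}, we get $|T|\le C(1+U)$. Since $|DU|\le2|T|$ by \eqref{grad}, Gronwall's inequality bounds $U$ and $T$ on bounded sets.

On the relative boundary of $S$ in $\Ob$, \eqref{cross} gives $x\cdot\bar\cE Tx\ge U(x)\ge c$, so $|Tx|\ge c$ there. By connectedness, $T(S)\supset\Omega^*\cap B_c$. Hence $|T(S)|\approx1\approx|S|$, and we may assume that the ratio of the densities tends to a positive constant. Letting $y$ range over $\Omega^*\cap B_c$ in \eqref{pair}, we also get $|T^{-1}|\le C(1+G(0,\cdot))$. So $T^{-1}$ is bounded on bounded sets, again by \eqref{grad}.

By \eqref{cross}, $U(x')\ge U(x)+(x'-x)\cdot\bar\cE Tx$. So, along a subsequence, $U$ converges locally uniformly to a convex function $U_\infty\ge0$ with $U_\infty(0)=0$, and $T\to DU_\infty$ almost everywhere. The set $\{U_\infty<c\}$ is bounded. By the bound on $T^{-1}$, the gradient $DU_\infty$ pushes a multiple of Lebesgue measure on the limit source to Lebesgue measure on the limit target.

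In case (b) we have $\nu\cdot\nu^*>0$. Otherwise the rays in direction $-\nu^*$ would stay in the source, with $U_\infty$ nonincreasing along them, and $\{U_\infty<c\}$ would be unbounded. After multiplying $L$ by a fixed matrix, we may thus assume $\nu=\nu^*=e_n$. Since $D_nU_\infty\ge0$, the even extension of $U_\infty$ in $x_n$ is convex.

In both cases we obtain an entire Aleksandrov solution of $\det D^2U_\infty=\text{const}>0$. By the J\"orgens-Calabi-Pogorelov theorem (see \cite{F}), every such convex function is a quadratic polynomial. So $U_\infty=\frac12x\cdot Bx$, with $Be_n$ parallel to $e_n$ in case (b). Replace $L$ by $LB^{-1/2}$ and apply Lemma \ref{unif}.
\end{proof}

\subsection{Sobolev regularity}
We prove Theorem \ref{Th2}(ii) by a covering argument in the spirit of \cite{C90}. In case (a) of Lemma \ref{blow}, the rescaled measure $W=\cE DT\ge0$ satisfies
$$\int_{B_R}\tr W=(1+o(1))\int_{B_R}\dv T\to n|B_R|$$
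for each $R$, and $\det W_a\to1$ uniformly on $B_R$. The function $\tr W_a-n-\log\det W_a$ is nonnegative, vanishes only at $I$, and grows at least linearly. Hence the total variation of $DT-I\,dx$ on $B_R$ tends to zero. In the original variables, this means that the total variation of $DT-N_j\,dx$ on $S$ is $o(|N_j||S|)$, for constant matrices $N_j$ with $|N_j|\approx h_j|L_j^{-1}|^2$.

Let $\mathfrak m=|DT|$, and write $S(x,h)=S_h(Tx)$ and $a(x,h)=\mathfrak m(S(x,h))/|S(x,h)|$. Arguing by contradiction, we conclude that for each $\eta>0$ there is $h_\eta>0$ such that
\begin{equation}\label{GR}
|\mathfrak m-a(x,h)\,dx|(S(x,h))\le\eta\,a(x,h)|S(x,h)|,\qquad a(x,h)\le h^{-\eta},
\end{equation}
whenever $h\le h(x):=\min\{h_\eta,\dist(x,\partial\Omega)^3\}$.

By Lemmas \ref{engulf} and \ref{sec}(ii), the sets $S(x,h)$ are the balls of a quasi-metric for which Lebesgue measure is doubling. So Lebesgue's differentiation theorem holds for them. Also, by Vitali's lemma, any family of them has a subfamily $S_i=S(x_i,h_i)$ covering all the centres, for which the sets $S_i'=S(x_i,h_i/C)$ are disjoint. Let $\vartheta$ be the density of the absolutely continuous part of $\mathfrak m$, and take $\eta$ small. Then \eqref{GR} gives
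\begin{equation}\label{big}
|S_i'\cap\{\vartheta>a(x_i,h_i)/2\}|\ge c|S_i| .
\end{equation}
In particular $\mathfrak m(S_i)\le C\int_{S_i'}\vartheta$. Covering a compact null subset of $\Omega$ by arbitrarily small sections, we see that $\mathfrak m$ has no singular part.

For almost every $x$ with $\vartheta(x)>t$ and $h(x)^{-\eta}\le t/2$, repeated halving of $h(x)$ produces a height with $t/4<a(x,h)\le t/2$. Indeed, by \eqref{GR} each halving changes $a$ by a factor $1+O(\eta)$. At this height, \eqref{GR} gives $|S(x,h)\cap\{\vartheta>t\}|\le\eta|S(x,h)|$. Using \eqref{big} and the covering, we get for large $t$
$$|\{\vartheta>t\}|\le C\eta\,|\{\vartheta>t/8\}|+C_\eta t^{-1/(3\eta)} .$$
If $C\eta8^p<1$ and $3\eta p<1$, then $\vartheta\in L^p(\Omega)$. Since $Du=P(\cdot,T,u)$, this proves Theorem \ref{Th2}(ii).

\subsection{H\"older continuity of second derivatives}
It remains to improve flatness. For related results in optimal transportation see \cite{CF,GO,MO}. The idea of approximating the displacement by a harmonic gradient is that of Goldman and Otto \cite{GO}; we use an $L^1$ version.

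Say that a rescaled problem has \emph{error at most $\tau$ in $B_R$} if $|\cE-I|$, $|f-1|$, $|f^*-1|\le\tau$ there, and one of two cases holds. In the \emph{interior case}, both domains contain $B_R$. In the \emph{boundary case}, they agree in $B_R$ with $\{x_n>\varphi(x')\}$ and $\{y_n>\varphi^*(y')\}$, where $x'=(x_1,\dots,x_{n-1})$ and $|\varphi|_{C^1},|\varphi^*|_{C^1}\le\tau$.

\begin{lemma}\label{step}
There are $\theta,\ep_0\in(0,\frac18)$ and $C$, depending only on $n$ and $\alpha$, with the following property. Suppose that $0<\ep\le\ep_0$, that the error in $B_2$ is at most $\ep_0\ep$, and that
\begin{equation}\label{flat}
\sup_{\Omega\cap B_1}|Tx-x|\le\tfrac12,\qquad\int_{\Omega\cap B_1}|Tx-x|\le\ep .
\end{equation}
Then there are a symmetric matrix $B$ with $\det B=1$ and a vector $p$, with $|B-I|+|p|\le C\ep$, such that \eqref{flat} holds with $\theta^\alpha\ep$ in place of $\ep$ in the variables $\tilde x,\tilde y$ given by
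$$x=\theta B^{-1/2}\tilde x,\qquad y=p+\theta B^{1/2}\tilde y .$$
In the boundary case $Be_n$ is parallel to $e_n$ and $p_n=0$.
\end{lemma}

\begin{proof}
Take a sequence of problems with $\ep_0\to0$. It suffices to obtain the conclusion along a subsequence, with $\theta$ and $C$ depending only on $n,\alpha$. By Lemma \ref{unif}, $Tx-x\to0$ uniformly on $\Ob\cap\bar B_{3/4}$. By connectedness, $T^{-1}(\Omega^*\cap B_{1/2})\subset B_{3/4}$. The field $\Xi=(Tx-x)/\ep$ is bounded in $L^1(\Omega\cap B_1)$ and has the following properties.

First, by \eqref{grad}, $\Xi=Dw+o(1)$ uniformly, where $\ep w=G(x,T0)+T0\cdot x-|x|^2/2$.

Second, $\dv\Xi\ge-o(1)\,dx$. Indeed $W=\cE DT\ge0$ has $\det W_a=1+o(\ep)$, so that $\dv T\ge(1-o(\ep))\tr W\ge(n-o(\ep))\,dx$.

Third, the normal component of $\Xi$ on $\partial\Omega\cap B_1$ is $o(1)$. This is because $T(\partial\Omega)=\partial\Omega^*$, the functions $\varphi,\varphi^*$ are $o(\ep)$ in $C^1$, and $|\Xi|\le1/\ep$.

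Fourth, $\int_\Omega\Xi\cdot D\zeta\to0$ for $\zeta\in C_0^\infty(B_{1/2})$. To see this, note that $\int(\zeta\circ T)f=\int\zeta f^*$ implies $\int_\Omega(\zeta\circ T-\zeta)=o(\ep)$, while $\int_{\Omega\cap B_{3/4}}|Tx-x|^2=o(\ep)$.

In the boundary case, let $\Psi(x)=x+\varphi(x')e_n$. Replace $w$ and $\Xi$ by $w\circ\Psi$ and $(D\Psi)^{-1}\Xi\circ\Psi$, and extend both by reflection across $\{x_n=0\}$, with $w$ even. Since $|D\varphi||\Xi|=o(1)$, we still have $\Xi=Dw+o(1)$. In both cases, $\dv\Xi$ is now bounded below in $B_{2/3}$ by a measure of mass $o(1)$. As $\Xi$ is bounded in $L^1$, the measures $\dv\Xi$ are locally bounded.

Thus $\Delta w$ is a locally bounded measure plus the divergence of a field tending uniformly to zero. Split $w$ locally into the two corresponding Newtonian potentials and a harmonic function. This shows that $Dw$ is precompact in $L^1(B_{1/2})$. By the fourth property, a limit is the gradient of a harmonic function $w_\infty$. It satisfies $\int_{B_{1/2}}|Dw_\infty|\le2$, and in the boundary case $w_\infty$ is even in $x_n$.

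Put $B=\exp(\ep D^2w_\infty(0))$ and $p=\ep Dw_\infty(0)$. Then
$$\int_{\Omega\cap B_{2\theta}}|Tx-Bx-p|\le(C\theta^{n+2}+o(1))\ep .$$
In the new variables the integral in \eqref{flat} is therefore at most $(C\theta+o(1))\ep$, and the supremum is $o(1)$. Choose $\theta$ with $C\theta<\theta^\alpha$.
\end{proof}

\begin{lemma}\label{iter}
Suppose that the error in $B_4$, and the $C^\alpha$ seminorms there of $\cE$, $f$, $f^*$, $D\varphi$, $D\varphi^*$, are at most $\eta$. Suppose that $|Tx-x|\le\frac14$ on $\Omega\cap B_2$, that $\int_{\Omega\cap B_2}|Tx-x|\le\eta$, and that $0\in\partial\Omega$ in the boundary case. If $\eta$ is small, there is an affine mapping $\Lambda$ such that, for $r\le\frac12$,
$$\int_{\Omega\cap B_r}|T-\Lambda|\le C\eta r^{n+1+\alpha},\qquad\sup_{\Omega\cap B_r}|T-\Lambda|\le o(1)\,r,$$
where $o(1)\to0$ as $\eta\to0$. Moreover $|D\Lambda-I|\le C\eta$, the matrix $\cE(0,T0)D\Lambda$ is symmetric, and $\det D\Lambda=f(0)/f^*(T0)$.
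\end{lemma}

\begin{proof}
By affine changes and constant factors within $C\eta$ of the identity, arrange that $\cE(0,T0)=I$ and $f(0)=f^*(T0)=1$. In the boundary case, arrange also that the tangent planes of the boundaries at $0$ and $T0$ are $\{x_n=0\}$ and $\{y_n=0\}$.

We apply Lemma \ref{step} repeatedly, with $\ep=C_1\eta\theta^{i\alpha}$ after $i$ steps. At that stage the variables are given by $x=\theta^iL_i\tilde x$ and $y=p_i+\theta^iL_i^{-t}\tilde y$, where $\det L_i=1$ and $|L_i-I|\le CC_1\eta$. In the boundary case the two tangent planes are preserved. By \eqref{flat}, $|p_i-T0|\le\theta^i$. So the error in $B_2$ is at most $C\eta\theta^{i\alpha}$, and the iteration continues if $C_1$ is large and $\eta$ is small.

The mappings $\Lambda_i(x)=p_i+L_i^{-t}L_i^{-1}x$ satisfy $|\Lambda_{i+1}-\Lambda_i|\le C\eta\theta^{i(1+\alpha)}$ on $B_{\theta^i}$. Their limit $\Lambda$ has the stated properties. The bound on the supremum comes from Lemma \ref{unif}, applied at each stage.
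\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}(iii)]
Fix $x_0\in\partial\Omega$. Lemma \ref{blow}(b), with $x_j=x_0$, provides coordinates in which Lemma \ref{iter} applies about every $\bar x\in\partial\Omega\cap B_1$, with $\eta$ as small as we wish. Let $\Lambda_{\bar x}$ be the resulting affine mapping.

Let $x_1\in\Omega\cap B_{1/8}$, let $\bar x$ be a nearest boundary point, and let $r_1=|x_1-\bar x|$. By the last assertion of Lemma \ref{iter}, changes close to the identity make $\Lambda_{\bar x}$ the identity, $\cE(\bar x,T\bar x)=I$ and $f(\bar x)=f^*(T\bar x)=1$. Now dilate both variables about $x_1$ by $10/r_1$. Then $T$ is uniformly close to the identity on $B_8$, so both domains contain $B_4$. The interior case of Lemma \ref{iter} applies, with $C\eta r_1^\alpha$ in place of $\eta$. Scaling back gives
$$\inf_{\Lambda\text{ affine}}\int_{\Omega\cap B_r(x_1)}|T-\Lambda|\le Cr^{n+1+\alpha}$$
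for $r\le r_1/30$. For larger $r$ the same bound follows from the estimate at $\bar x$. By Campanato's characterization of H\"older spaces, $T$ is $C^{1,\alpha}$ up to the boundary near $x_0$.

Near an interior point we use Lemma \ref{blow}(a) and Lemma \ref{iter} directly. By compactness $T\in C^{1,\alpha}(\Ob)$, and hence $Du=P(\cdot,T,u)\in C^{1,\alpha}(\Ob)$.
\end{proof}

\subsection{Existence}\label{S54}
We construct generalized solutions by the usual discrete approximation; compare \cite{T14}. Approximate $f\,dx$ weakly by measures $\sum_{i=0}^Na_i\delta_{x_i}$ of the same mass, where $a_i>0$, the points $x_i\in\Ob$ are distinct, and $x_0$ is the given point. Let $R$ be slightly larger than $K_0d$. For $u_1,\dots,u_N\in[u_0-R,u_0+R]$ put
$$v_N=\max_{0\le i\le N}g^*(x_i,\cdot,u_i),\qquad\Omega_i^*=\{y\in\Omega^*\mid v_N(y)=g^*(x_i,y,u_i)\}.$$
Where two of these functions agree, their gradients differ by A1*. So the cells overlap in null sets, and their $f^*$-masses depend continuously on the $u_i$. By A5 and \eqref{u0},
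\begin{equation}\label{lip}
\Omega^*_i\ne\emptyset\quad\Longrightarrow\quad u_i\le u_j+K_0\dist_{\Ob}(x_i,x_j)\quad\text{for all }j,
\end{equation}
where $\dist_{\Ob}$ is the path metric.

Consider the compact set of $(u_1,\dots,u_N)$ for which $\int_{\Omega_i^*}f^*\le a_i$ for all $i\ge1$. By \eqref{lip} it contains $(u_0+R,\dots,u_0+R)$. Minimize $\sum u_i$ over it. The cell $\Omega_0^*$ has mass at least $a_0$, so \eqref{lip} gives $u_i>u_0-R$ for all $i$. If one of the mass inequalities were strict, we could lower that $u_i$, since this only shrinks the other cells. Hence every cell $\Omega_i^*$ has mass exactly $a_i$.

By \eqref{lip}, the values $u_i$ extend to a function on $\Ob$ which is $K_0$-Lipschitz in the path metric. Along a subsequence these functions converge uniformly to some $u$, with $u(x_0)=u_0$, and \eqref{range} follows from \eqref{u0}. As the points $x_i$ become dense, $v_N\to v$ uniformly. Any weak limit of $\sum\delta_{x_i}\otimes(f^*1_{\Omega_i^*}dy)$ has marginals $f\,dx$, $f^*dy$ and is carried by $\{G=0\}$. This completes the proof of Theorem \ref{Th2}.

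\begin{proof}[Proof of Theorem \ref{Th1}]
Theorem \ref{Th2} gives a solution $u\in C^{2,\alpha}(\Ob)$ with $u(x_0)=u_0$. The homeomorphism $Tu$ has nonvanishing Jacobian, so it is a $C^{1,\alpha}$ diffeomorphism. The nonnegative matrix $D^2u-A=E\,DTu$ is then positive definite on $\Ob$.

For the last assertion, let $\varphi^*$ now be a $C^{3,\alpha}$ defining function of $\Omega^*$, negative inside. Then $\mathcal B(\cdot,u,Du)=0$ on $\partial\Omega$, where $\mathcal B=\varphi^*\circ Y$. The vector $D(\varphi^*\circ Tu)=(D^2u-A)\mathcal B_p$ is a positive multiple of the outer normal, so this condition is strictly oblique. After flattening $\partial\Omega$, the tangential difference quotients of $u$ solve uniformly elliptic linear oblique problems. Their coefficients and data are bounded in $C^\alpha$ for the equation and in $C^{1,\alpha}$ for the boundary condition. The Schauder estimates \cite[Section 6.7]{GT} bound the quotients in $C^{2,\alpha}$. Solving the equation for the double normal derivative, and using interior estimates away from $\partial\Omega$, we get $u\in C^{3,\alpha}(\Ob)$.
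\end{proof}

\begin{remark}\label{sharp}
The exponent in Theorem \ref{Th1} is optimal. If $\Omega$ and $f^*$ are smooth and $Tu$ is a $C^{1,\alpha}$ diffeomorphism of the closures, then necessarily $f\in C^\alpha(\Ob)$ and $\partial\Omega^*\in C^{1,\alpha}$. Already in optimal transportation, $Tu$ may be discontinuous for smooth densities if A3w fails \cite{L}, or if the target is not $c^*$-convex \cite{MTW}. Theorem \ref{Th2}(ii) is false for $p=\infty$, even when $g=x\cdot y-z$ and the densities are constant; see \cite{CT}.
\end{remark}

\begin{remark}
Parts (ii) and (iii) of Theorem \ref{Th2} use compactness, and we have not tracked the dependence of the norms on the data. We make no assertion about uniqueness.
\end{remark}

\section{Applications in geometric optics}\label{S6}

A beam parallel to $e_{n+1}$ passes through $\Omega\times\{0\}\subset\R^{n+1}$ with intensity $f$. It is to be redirected by the graph of $u$ onto the graph of a smooth function $\Phi$ over $\Omega^*$, with prescribed intensity $f^*$. The structure conditions quoted below are recorded in \cite[Section 4]{JT}.

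\subsection{Reflection}
The generating function is
$$g(x,y,z)=\Phi(y)-\frac z2+\frac{|x-y|^2}{2z},\qquad z<0 .$$
On the appropriate set $\Gamma$ it satisfies A1, A2, A1* and A5, with $J_0=(m_0,\infty)$, where $m_0$ is the supremum of $\Phi(y)+(x-y)\cdot D\Phi(y)$ over $\Omega\times\Omega^*$. Condition A3w says that $1/Z$ is locally convex in $p$.

Assume this, together with C and \eqref{mass}. Then a reflector passes through every point $(x_0,u_0)$ with $x_0\in\Ob$ and $u_0>m_0+2K_0d$. It is $C^{2,\alpha}$ up to its edge if the domains are $C^{1,\alpha}$ and the intensities are positive and $C^\alpha$ on the closures. If the domains have corners, or the intensities are only positive and continuous there, it still belongs to $W^{2,p}(\Omega)$ for all finite $p$.

\subsection{Refraction}
If $\kappa\ne1$ is the ratio of the refractive indices, the generating function is
$$g(x,y,z)=\Phi(y)-\frac1{|\kappa^2-1|}\Big(\kappa z+\sqrt{z^2+(\kappa^2-1)|x-y|^2}\Big).$$
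Conditions A1, A2, A1* and A5 hold, with $J_0$ a half-line unbounded below. Condition A3w says that $(1-\kappa^2)\sqrt{1+(1-\kappa^2)|p|^2}\,/Z$ is locally convex in $p$. Under this condition, C and \eqref{mass}, we obtain refractors with the same regularity through all sufficiently low points. In both models A3w holds automatically when $\Phi$ is constant.

\begin{thebibliography}{99}

\bibitem{C90} L. A. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation, Ann. of Math. 131 (1990).

\bibitem{C92} L. A. Caffarelli, Boundary regularity of maps with convex potentials, Comm. Pure Appl. Math. 45 (1992).

\bibitem{C96} L. A. Caffarelli, Boundary regularity of maps with convex potentials II, Ann. of Math. 144 (1996).

\bibitem{CF} S. Chen and A. Figalli, Boundary $\varepsilon$-regularity in optimal transportation, Adv. Math. 273 (2015).

\bibitem{CLiW} S. Chen, Y. Li and X. Wang, Global $W^{2,p}$ regularity in optimal transport, arXiv:2607.24666.

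\bibitem{CLW} S. Chen, J. Liu and X.-J. Wang, Global regularity for the Monge-Amp\`ere equation with natural boundary condition, Ann. of Math. 194 (2021).

\bibitem{CT} T. C. Collins and F. Tong, Boundary regularity of optimal transport maps on convex domains, arXiv:2507.05395.

\bibitem{F} A. Figalli, The Monge-Amp\`ere equation and its applications, European Mathematical Society, 2017.

\bibitem{FKM} A. Figalli, Y.-H. Kim and R. J. McCann, H\"older continuity and injectivity of optimal maps, Arch. Ration. Mech. Anal. 209 (2013).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic partial differential equations of second order, Springer, 2001.

\bibitem{GO} M. Goldman and F. Otto, A variational proof of partial regularity for optimal transportation maps, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{GK} N. Guillen and J. Kitagawa, Pointwise estimates and regularity in geometric optics and other generated Jacobian equations, Comm. Pure Appl. Math. 70 (2017).

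\bibitem{HW} Y. Hong and F. Wang, Boundary $C^{2,\gamma}$ regularity for optimal transport potentials under the A3s MTW condition, arXiv:2611.24027.

\bibitem{JLLS} F. Jiang, J. Liu, J. Lu and C. Sun, Global regularities for the Dirichlet problem of Monge-Amp\`ere type equations, arXiv:2611.32891.

\bibitem{JT} F. Jiang and N. S. Trudinger, On the second boundary value problem for Monge-Amp\`ere type equations and geometric optics, Arch. Ration. Mech. Anal. 229 (2018); arXiv:1707.01190.

\bibitem{KM} Y.-H. Kim and R. J. McCann, Continuity, curvature, and the general covariance of optimal transportation, J. Eur. Math. Soc. 12 (2010).

\bibitem{LWW} Li, Wang and Wang, Global regularity in optimal transportation under the A3w condition, preprint, 2026, as cited in \cite{JLLS}.

\bibitem{L} G. Loeper, On the regularity of solutions of optimal transportation problems, Acta Math. 202 (2009).

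\bibitem{MTW} X.-N. Ma, N. S. Trudinger and X.-J. Wang, Regularity of potential functions of the optimal transportation problem, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem{MO} T. Miura and F. Otto, Sharp boundary $\varepsilon$-regularity of optimal transport maps, Adv. Math. 381 (2021).

\bibitem{R} C. Rankin, Strict $g$-convexity for generated Jacobian equations with applications to global regularity, SIAM J. Math. Anal. 55 (2023).

\bibitem{T14} N. S. Trudinger, On the local theory of prescribed Jacobian equations, Discrete Contin. Dyn. Syst. 34 (2014).

\bibitem{T21} N. S. Trudinger, On the local theory of prescribed Jacobian equations revisited, arXiv:2011.00691.

\bibitem{T22} N. S. Trudinger, A note on second derivative estimates for Monge-Amp\`ere type equations, arXiv:2204.01039.

\bibitem{TW} N. S. Trudinger and X.-J. Wang, On the second boundary value problem for Monge-Amp\`ere type equations and optimal transportation, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 8 (2009).

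\bibitem{Y} Y. Yuan, A monotonicity approach to Pogorelov's Hessian estimates for Monge-Amp\`ere equation, Math. Eng. 5 (2023).

\end{thebibliography}

\end{document}
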